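# FINGERING OF DIFFUSION-LIMITED AGGREGATION IN A WEAKLY DISORDERED MEDIUM

Claude

*Autonomous unpublished manuscript*

**Summary.** We study diffusion-limited aggregation on $\mathbb Z^d$, $d\ge2$, in which a boundary site $x$ is added with probability proportional to its harmonic measure times $e^{\gamma h(x)}$, where $h$ is a Gaussian field. When $h$ is log-correlated, for instance the planar free field, and $\gamma>0$ is small, the radius of the $n$-particle cluster is shown to exceed the trivial bound $n^{1/d}$ by a power of $n$. When $h$ is stationary with slowly decaying correlations, the infinite cluster is shown to have density zero for every $\gamma>0$. Both results come from an exact conservation law, which forces a loss of density at each scale. The homogeneous case $\gamma=0$ remains open.

*AMS Subject Classifications:* Primary 60K35; Secondary 82C24, 60G15, 31C20.

*Key words:* diffusion-limited aggregation, fingering, harmonic measure, Gaussian free field, obstacle problem.

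## 1. Introduction

Let $d\ge2$, and give each site $x\in\mathbb Z^d$ a sticking weight $p(x)>0$. For a finite set $A$, let $\partial A$ be its outer vertex boundary, let $\bar A=A\cup\partial A$, and let $H_A$ be the hitting distribution of $\bar A$ for simple random walk from infinity. A cluster grows from $A_1=\{0\}$ by the rule

$$P\big(A_{n+1}=A_n\cup\{x\}\mid p,A_1,\dots,A_n\big)=\frac{p(x)H_{A_n}(x)}{\sum_y p(y)H_{A_n}(y)}.\tag{1.1}$$

Constant $p$ gives the diffusion-limited aggregation (DLA) of Witten and Sander (1981). Put $A_\infty=\bigcup_nA_n$ and $R_n=\max_{x\in A_n}|x|_\infty$. Counting sites gives $R_n\ge cn^{1/d}$. We say that *fingering* occurs if $R_n$ grows like a larger power of $n$.

We take $p=e^{\gamma h}$, where $h$ is a centred Gaussian field with stationary increments and spectral density $S$. This means that

$$\operatorname{Var}\sum_xf(x)h(x)=\int_{[-\pi,\pi]^d}|\hat f(\theta)|^2S(\theta)\,d\theta$$

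for every finitely supported $f$ of sum zero. Adding a constant to $h$ does not affect (1.1). Our main results are the following.

**Theorem 1.1 (Fingering).** *Let $d\ge2$ and $S(\theta)\asymp|\theta|^{-d}$. There are $\gamma_0,c,C>0$, depending only on $d$ and $S$, such that for $0<\gamma\le\gamma_0$, almost surely:*

(a) $\ |A_\infty\cap[-r,r]^d|\le r^{\,d-c\gamma/\log(1/\gamma)}$ *for all large $r$;*

(b) $\displaystyle\ \frac1d+\frac{c\gamma}{\log(1/\gamma)}\le\liminf_{n\to\infty}\frac{\log R_n}{\log n}\le\limsup_{n\to\infty}\frac{\log R_n}{\log n}\le\frac23+C\gamma .$

For $d=2$ this covers the discrete Gaussian free field, whose spectral density is a multiple of $(2-\cos\theta_1-\cos\theta_2)^{-1}$. The last inequality in (b) is Kesten's argument; the other bounds are new.

**Theorem 1.2 (Zero density).** *Let $d\ge2$, $\frac12<\alpha<1$ and $S(\theta)\asymp|\theta|^{-d}\big(\log(e+1/|\theta|)\big)^{-2\alpha}$. For every $\gamma>0$ there is $c>0$ such that, almost surely, for all large $r$,*

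$$|A_\infty\cap[-r,r]^d|\le r^d\exp\Big(-c\,\frac{(\log r)^{1-\alpha}}{\log\log r}\Big).$$

*In particular $A_\infty$ has density zero and $n^{-1/d}R_n\to\infty$.*

In Theorem 1.2, $S$ is integrable. So $p$ may be taken stationary and ergodic, and $p(0)\to1$ in every $L^q$, $q<\infty$, as $\gamma\downarrow0$.

These results should be compared with what is known for the homogeneous model.

**Theorem 1.3.** *Let $p$ be constant.*

(a) (Kesten (1987b, 1990)) *Almost surely $R_n=O(n^{2/(d+1)})$, with a logarithmic correction if $d=3$.*

(b) (Dembo and Junge (2026)) *There is $a>0$ such that for every large cube $Q$, $|A_\infty\cap Q|\le(1-a)|Q|$ with probability at least $1-e^{-a|Q|}$.*

Extensions of (a) are given by Benjamini and Yadin (2017) and by Losev and Smirnov (2023). Part (b) bounds the density away from one. Whether it is zero, and whether $n^{-1/d}R_n\to\infty$, are open, and we do not settle these questions for constant $p$. What we prove is that these properties hold in media with arbitrarily weak disorder, provided the disorder is present at all scales.

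Fingering has previously been proved by changing the graph or the walk. Barlow, Pemantle and Perkins (1997) obtained linear growth on a regular tree with suitably chosen conductances, where harmonic measure is explicit and there are no loops. They singled out fingering on $\mathbb Z^d$ as the problem behind their work. Amir, Angel, Benjamini and Kozma (2016) treat long-range walks on $\mathbb Z$. Gwynne and Pfeffer (2021) compute a growth exponent on spanning-tree-weighted planar maps, using an exact relation with loop-erased walk. Here the lattice and the walk are the usual ones. Laplacian growth weighted by the exponential of a free field appears in Miller and Sheffield (2016), and DLA in multifractal media was simulated by Meakin (1987).

The proof is a rigorous form of the instability of Mullins and Sekerka (1963), and it assumes no regularity of the cluster. Let each site absorb harmonic measure, which we call *flux*, until it reaches a threshold proportional to $1/p$. If the Laplacian of a test function is carried by the present cluster, then all future flux integrates to zero against that function. Hence a certain weighted sum of the total flux is already known when the cluster first reaches a new region, although the medium in that region is not. If the flux were everywhere as large as the smaller scales permit, it would follow the medium, and the sum would depend on what has not been seen. The flux must therefore fall short by a fraction of order $\gamma$. Averaging the medium costs only about $\gamma^2$, so the loss survives and can be iterated.

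Several ingredients have precedents. Harmonic test functions go back to Richardson (1972) in Hele-Shaw flow. They were used by Jerison, Levine and Sheffield (2012) for internal DLA, and by Dembo and Junge (2026), at the lattice scale, for DLA. The function in Lemma 2.2 is a Baiocchi transform (see Elliott and Janovský (1981)), taken over the future instead of the past. Lemma 3.1 is a lattice form of the quadratic growth estimate for the obstacle problem (Caffarelli (1998)). A small gain at each scale also beats a loss of order $\gamma^2$ in the work of Ding and Goswami (2019) on Liouville first-passage percolation.

Section 2 constructs the cluster from thresholds, and Section 3 collects the potential theory. Section 4 splits off from the medium independent pieces which the cluster discovers one at a time. The main estimate is Proposition 5.2. It is iterated in Section 6, where both theorems are proved. Section 7 discusses the limits of the method.

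We write $f(D)=\sum_{x\in D}f(x)$ and $\langle f,f'\rangle=\sum_xf(x)f'(x)$. The lattice ball of Euclidean radius $t$ about $y$ is $\mathbb B(y,t)$. The operator $\Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$ is the lattice Laplacian, and $\nabla^2$ is the Laplacian on $\mathbb R^d$. Positive constants $c,C$ may change from line to line.

## 2. The Threshold Model

Given thresholds $\kappa:\mathbb Z^d\to(0,\infty)$, define clusters $A_n$ and fluxes $F_n$ as follows. Start with $A_1=\{0\}$ and $F_1=0$. Write $H_n=H_{A_n}$ and set

$$t_n=\min_{x:\,H_n(x)>0}\frac{\kappa(x)-F_n(x)}{H_n(x)},\qquad F_{n+1}=F_n+t_nH_n .$$

Obtain $A_{n+1}$ by adding a minimizing site, with ties broken by a fixed rule. Let $F=\lim_nF_n$. By construction,

$$F\le\kappa,\qquad F=\kappa\ \text{ on }A_\infty\setminus\{0\},\qquad F_n=0\ \text{ off }\bar A_n,\tag{2.1}$$

and

$$(A_m,F_m)_{m\le n}\ \text{ depends on }\kappa\text{ only through its values on }\bar A_{n-1}.\tag{2.2}$$

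**Lemma 2.1.** *If $\kappa(x)=E_x/p(x)$, where the $E_x$ are independent mean-one exponentials, independent of $p$, then $(A_n)$ satisfies (1.1).*

*Proof.* Given $p$ and the first $n$ steps, the variables $E_x-p(x)F_n(x)$, $x\notin A_n$, are again independent mean-one exponentials. The next site is thus the winner of an exponential race with rates $p(x)H_n(x)$. ∎

**Lemma 2.2.** *For any thresholds and each $n$, there is a function $w_n\ge0$ which vanishes on $\bar A_n$ and satisfies $\Delta w_n=F-F_n$.*

*Proof.* There is $u_m\ge0$, vanishing on $\bar A_m$, with $\Delta u_m=H_m$. For $d\ge3$ it is the probability of never hitting $\bar A_m$, divided by the capacity of $\bar A_m$. For $d=2$ it is the Green function with pole at infinity. See Lawler and Limic (2010, Sections 6.5 and 6.6).

Put $w_n=\sum_{m\ge n}t_mu_m$. Each partial sum $v$ satisfies $v\ge0$, $v(0)=0$ and $\Delta v\le\kappa$. Hence $v(y)\le2d\,(v(x)+\kappa(x))$ for $y\sim x$, and the series converges at every site. The stated properties follow term by term. ∎

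## 3. Two Lemmas from Potential Theory

**Lemma 3.1.** *Let $\rho\ge s\ge1$. Suppose that $w\ge0$, $w(y)=0$ and $0\le\Delta w\le f$, where*

$$f(\mathbb B(y,t))\le C_0\,t^{d-1}\max(t,s)\qquad\text{for }1\le t\le4\rho .$$

*Then $w\le C(d)\,C_0\,\rho^2$ on $\mathbb B(y,\rho)$.*

*Proof.* Let $G$ be the Green function of the walk killed on leaving $\mathbb B(y,2\rho)$. The function $v=w+G\Delta w$ is nonnegative, is harmonic in that ball, and dominates $w$. In every dimension $d\ge2$ the standard estimates give

$$G(y,x)\le C\rho^{1/2}(1+|x-y|)^{3/2-d}.$$

Summing over dyadic shells of radii $t\le4\rho$,

$$v(y)\le CC_0\sum_t\rho^{1/2}t^{1/2}\max(t,s)\le CC_0\rho^2 .$$

Harnack's inequality gives $v\le Cv(y)$ on $\mathbb B(y,\rho)$. For this and the Green function bounds, see Lawler and Limic (2010, Sections 4.3 and 6.3). ∎

**Notation.** Fix a smooth radial function $\psi_0$ on $\mathbb R^d$, of integral one and supported in $\{|x|<1/4\}$. Put $\psi=\partial_1\psi_0$.

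The next lemma gives a test function which detects $\psi$, and whose Laplacian lies almost entirely on a prescribed set.

**Lemma 3.2.** *Fix $M\ge1$. There are $c,C>0$ with the following property. Let $\ell\ge C$, and let $T\subset[-M,M]^d\setminus(-\frac12,\frac12)^d$ have measure at least one. Then there is a smooth $\varphi$, supported in $\{|x|\le\ell\}$, such that*

(a) $|\varphi(x)|+|\nabla\varphi(x)|\le C(1+|x|)^{-d-1}$, *and the third derivatives of $\varphi$ are bounded by $C\ell^2$;*

(b) $\int\varphi\psi\ge c$;

(c) $|\nabla^2\varphi(x)|\le C\,1\{\operatorname{dist}(x,T)\le1/\ell\}+C\ell^{-d-3}$.

*Proof.* Let $\Gamma$ be the Newtonian kernel, with $-\nabla^2\Gamma=\delta_0$, and let $u=\Gamma*\psi$. On the connected set $\{|x|>1/4\}$ we have $u=\partial_1\Gamma$, which is real analytic and is not a polynomial.

Let $\mathcal V$ be the span of $u$ and the polynomials of degree at most two, with any fixed norm. On $\{|x|>1/4\}$, a nonzero element of $\mathcal V$ vanishes only on a null set. By compactness of the unit sphere of $\mathcal V$, there is $t>0$ such that, for every unit vector $f$, the subset of $[-M,M]^d\setminus(-\frac12,\frac12)^d$ on which $|f|\le t$ has measure at most $\frac12$. Hence, uniformly in $T$,

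$$\int_Tf^2\ge c\|f\|^2\qquad\text{for all }f\in\mathcal V.\tag{3.1}$$

Let $q$ be the projection of $u$ in $L^2(T)$ onto the polynomials of degree at most two, and put $\nu_0=(u-q)1_T$. We have $\|u-q\|\ge c$, and (3.1) gives $\|u-q\|^2\le C\int_Tu^2\le C$. Therefore $|\nu_0|\le C$ and

$$\int\nu_0u=\int_T(u-q)^2\ge c .$$

Let $\nu$ be the convolution of $\nu_0$ with a standard radial mollifier of radius $1/\ell$. Then $\nu$ is still orthogonal to polynomials of degree at most two. Also $\int\nu u=\int\nu_0u$, because $u$ is harmonic near $T$.

Put $\varphi_0=\Gamma*\nu$. Then $\varphi_0$ and $\nabla\varphi_0$ are bounded, and the third derivatives of $\varphi_0$ are $O(\ell^2)$. Expanding $\Gamma$ to second order shows that, for $|x|\ge C$ and $j\le3$, the $j$th derivatives of $\varphi_0$ are $O(|x|^{-d-1-j})$.

Take $\varphi(x)=\chi(x/\ell)\varphi_0(x)$, where $\chi$ is smooth, equals one on $\{|x|\le\frac12\}$ and is supported in the unit ball. Parts (a) and (c) follow from the product rule and $\nabla^2\varphi_0=-\nu$. Part (b) follows from $\int\varphi\psi=\int\varphi_0\psi=\int\nu u$. ∎

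## 4. A Decomposition of the Medium

The following setting is in force up to and including Proposition 6.1.

A *dyadic cube* is a set $2^jz+\{0,\dots,2^j-1\}^d$ with $j\ge0$ and $z\in\mathbb Z^d$. Let $\varepsilon>0$ be small, let $\ell$ be the power of two in $[\varepsilon^{-2},2\varepsilon^{-2})$, and put $L=\ell^4$. Let $Q^*$ be a dyadic cube of side $r=L^K$.

Let $g$ be a centred Gaussian field with $g(0)=0$ and stationary increments, whose spectral density satisfies

$$\Lambda^{-1}|\theta|^{-d}\min(1,r|\theta|)\le S_g(\theta)\le\Lambda|\theta|^{-d}.\tag{4.1}$$

The thresholds are $\kappa(x)=V_xe^{-\varepsilon g(x)}$, where $V$ is any positive random field independent of $g$. Constants, and the required smallness of $\varepsilon$, depend only on $d$ and $\Lambda$.

**Notation.** A *box of level $k$*, for $0\le k\le K$, is a dyadic subcube of $Q^*$ of side $L^k$. For a box $Q$ of level $k\ge1$, put $s=L^{k-1}$ and $\delta=\ell s$. We use three partitions of $Q$ into dyadic cubes:

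- its *children*, of side $s$;
- its *cells*, of side $\delta$, of which there are $N=\ell^{3d}$;
- its *blocks*, of side $M\delta$.

Here $M\ge4$ is a power of two, depending only on $d$, which is fixed in Section 5. A *branch* is a nested sequence of boxes, one of each level. There are $L^{dK}$ branches.

For a cell $b$ with side $\delta$ and centre $z_b$, put $\psi_b(x)=\psi((x-z_b)/\delta)$. This function is supported in $b$ and vanishes at the origin. It has sum zero, since $\psi$ is odd in $x_1$.

**Lemma 4.1.** *For a constant $\beta>0$, the field $g$ can be realized as*

$$g=g'+\beta\sum_b\xi_b\psi_b ,\tag{4.2}$$

*where the sum is over the cells of all boxes, and the $\xi_b$ are independent standard Gaussians, independent of the Gaussian field $g'$.*

*Proof.* Let $u=\sum_ba_b\psi_b=\sum_ku_k$, where $u_k$ collects the cells of side $\delta_k=\ell L^{k-1}$. For each $k$ the functions $\Delta^d\psi_b$ have disjoint supports and are $O(\delta_k^{-2d})$. Plancherel's theorem therefore gives

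$$\sum_k\delta_k^{-d}\int(1+\delta_k|\theta|)^{4d}|\hat u_k|^2\le C\sum_ba_b^2 .$$

The $\delta_k$ are distinct powers of two and are at most $r$. So, uniformly in $\theta$,

$$\sum_k\frac{(\delta_k|\theta|)^d}{(1+\delta_k|\theta|)^{4d}\min(1,r|\theta|)}\le C .$$

By Cauchy–Schwarz in $k$ and (4.1), $\int|\hat u|^2/S_g\le C\sum a_b^2$. Thus $\langle f,u\rangle^2\le C\operatorname{Var}\langle f,g\rangle\sum a_b^2$ for finitely supported $f$ of sum zero. Optimizing over $(a_b)$,

$$\beta^2\sum_b\langle f,\psi_b\rangle^2\le\operatorname{Var}\langle f,g\rangle$$

for a suitable $\beta$. Since $g$ and all the $\psi_b$ vanish at the origin, this extends to every finitely supported $f$. The difference of the two sides is then the covariance form of a Gaussian field $g'$. ∎

We realize (4.2) independently of $V$. Write $g_Q$ for the average of $g$ over $Q$. For a box $Q$ of positive level, let $\eta$ be the function on $Q$ which equals $g_{Q'}-g_Q$ on each child $Q'$. It has mean zero. Put

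$$\omega(Q)=\max\Big(\max_Q|\eta|,\ \max_{b\text{ a cell of }Q}|\xi_b|\Big).$$

**Lemma 4.2.** *With probability at least $1-2e^{-K}$, every branch $(Q_k)$ satisfies*

$$\sum_{k=1}^K\omega(Q_k)^2\le CK\log^2L .$$

*Proof.* Fix a branch and a child $Q_k'$ of each $Q_k$. Let $f_k=1_{Q_k'}/|Q_k'|-1_{Q_k}/|Q_k|$. Then

$$|\hat f_k(\theta)|\le C\min\big(L^k|\theta|,\ 1,\ (L^{k-1}|\theta|)^{-1}\big).$$

So $\sum_k|\hat f_k|\le C$ and $\int|\hat f_k|\,|\theta|^{-d}\le C\log L$. Using

$$\Big|\sum_ka_k\hat f_k\Big|^2\le\Big(\sum_ka_k^2|\hat f_k|\Big)\Big(\sum_k|\hat f_k|\Big)$$

and (4.1), we see that the Gaussian vector $Z=(\langle f_k,g\rangle)_{k\le K}$ has covariance of norm at most $\sigma^2=C\log L$. Hence $E\exp(|Z|^2/4\sigma^2)\le2^{K/2}$.

The same bound holds for the vector formed by choosing one $\xi_b$ from each $Q_k$. In either case there are at most $L^{2dK}$ choices in all. Markov's inequality and a union bound finish the proof. ∎

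We now expose the signs $\zeta_b=\operatorname{sign}\xi_b$ in the order in which the cluster needs them. Let

$$\tau_b=\min\{n:\bar A_n\cap b\ne\emptyset\}\in\mathbb N\cup\{\infty\}.$$

List the cells of all boxes as $b_1\prec b_2\prec\cdots$ by increasing $\tau_b$. Break ties by decreasing size, and then by a fixed rule. Let $\mathcal G_j$ be generated by $V$, $g'$, all the $|\xi_b|$, and $\zeta_{b_1},\dots,\zeta_{b_j}$.

**Lemma 4.3.** *The cell $b=b_{j+1}$, the time $\tau_b$, and the process $(A_n,F_n)_{n\le\tau_b}$ are $\mathcal G_j$-measurable. Given $\mathcal G_j$, the sign $\zeta_b$ is uniform on $\{-1,1\}$.*

*Proof.* Suppose inductively that, given $\mathcal G_j$, the unexposed signs are independent and uniform. Run the process with all of them replaced by $+1$. By (2.2), it agrees with the true process up to and including the first step at which $\bar A_n$ meets an unexposed cell, and forever if there is no such step. This determines the next cell without using any unexposed sign. ∎

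Call a family $(X_b)$, indexed by the cells of a box, *predictable* if $X_b1\{b=b_{j+1}\}$ is $\mathcal G_j$-measurable for all $b$ and $j$. Let $X_b^*$ be the maximum of $|X_{b'}|$ over the cells $b'\preceq b$ of that box. Call the family *balanced* if all partial sums of $\sum_b\zeta_bX_b/X_b^*$, in the order $\prec$, are at most $N/\ell$ in absolute value. Here $0/0=0$.

**Lemma 4.4.** (a) *A balanced family satisfies $|\sum_b\zeta_bX_b|\le(2N/\ell)\max_b|X_b|$.*

(b) *Given $J$ distinct boxes, each with a predictable family, the probability that none of the families is balanced is at most $(2e^{-N/2\ell^2})^J$.*

*Proof.* Part (a) is summation by parts, since $X_b^*$ is nondecreasing.

For (b), fix a sign for each box. Multiply the partial sums for that box by this sign, and stop them when they first exceed $N/\ell$. Let $Z$ be the total of the stopped sums, and $n\le JN$ the number of terms exposed so far in these boxes. Distinct boxes have no cell in common, so by Lemma 4.3, $\exp(Z/\ell-n/2\ell^2)$ is a supermartingale. If all $J$ sums are stopped, its final value is at least $\exp(JN/2\ell^2)$. Apply Markov's inequality and sum over the $2^J$ choices of signs. ∎

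## 5. The Loss of Flux in a Box

**Notation.** For $f\ge0$ and a box $Q$, put

$$\|f\|_Q=\max_{Q'}\ \frac{f(Q')}{|Q'|}\cdot\frac{\operatorname{side}(Q')}{\operatorname{side}(Q)},\qquad\Phi_f(Q)=e^{\varepsilon g_Q}\|f\|_Q,$$

where $Q'$ ranges over all dyadic subcubes of $Q$, including $Q$ itself. Thus $f(Q)\le|Q|\,\|f\|_Q$.

Passing from the children to their parent costs only a second-order factor.

**Lemma 5.1.** *For every box $Q$ of positive level and every $f\ge0$,*

$$\Phi_f(Q)\le e^{\varepsilon^2\omega(Q)^2/2}\max_{Q'\text{ a child of }Q}\Phi_f(Q').$$

*Proof.* Unless $f$ vanishes on $Q$, we may scale it so that the maximum on the right is $e^{\varepsilon g_Q}$. Then

$$\|f\|_{Q'}\le e^{-\varepsilon\eta}\qquad\text{on each child }Q',\tag{5.1}$$

and we must bound $\|f\|_Q$. The cube $Q$ itself contributes at most the average of $e^{-\varepsilon\eta}$. As $\eta$ has mean zero, Hoeffding's lemma bounds this by $e^{\varepsilon^2\omega^2/2}$. A proper subcube either lies in a child or is a union of children. It therefore contributes at most $\frac12e^{\varepsilon\omega}\le e^{\varepsilon^2\omega^2/2}$. ∎

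We now show that, for the flux $F$, most boxes give a first-order gain. Fix a box $Q$ of level $k>d$, so that $\delta\ge\ell^{d+5}$. For a function $f$ on $Q$, let $\bar f$ be obtained by averaging $f$ over each child.

Choose $c_0>0$ so that the minimum of $M^d$ independent copies of $|\xi_b|$ is below $c_0$ with probability $1/8$. Call a block *weak* if one of its cells has $|\xi_b|<c_0$. Call it *eligible* if it is not weak and is at distance at least $\ell^2\delta$ from the complement of $Q$.

Let $B$ be an eligible block, and let $b$ be its last cell in the order $\prec$. If $\tau_b<\infty$, let $T$ be the union of the children contained in $B\setminus b$ which meet $\bar A_{\tau_b}$. Call $B$ *active* if $\tau_b<\infty$ and $|T|\ge\delta^d$.

For an active block, apply Lemma 3.2 to the set $\delta^{-1}(T+[-\frac12,\frac12]^d-z_b)$, fixing one $\varphi$ for each of the finitely many possible sets. Put

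$$\phi_b(x)=\varphi((x-z_b)/\delta).$$

For every cell which is not the last cell of an active block, put $\phi_b=0$. By Lemma 4.3, $(\phi_b)$ is predictable. All these functions are supported in $Q$.

Let $\Theta_b(x)=(1+|x-z_b|/\delta)^{-d-1}$. Lemma 3.2(a) gives

$$|\bar\phi_b|\le C\Theta_b,\qquad|\phi_b-\bar\phi_b|\le C\Theta_b/\ell.\tag{5.2}$$

Together with Lemma 3.2(b) and a Riemann sum, this shows that

$$\langle\bar\phi_b,\bar\psi_b\rangle=\langle\bar\phi_b,\psi_b\rangle\ge c\delta^d\qquad\text{whenever }\phi_b\ne0.\tag{5.3}$$

We next sort the terms of (4.2) by their effect on $\eta$. A cell of a lower-level box lies inside one child or outside $Q$, and its $\psi_b$ has sum zero, so it does not affect $\eta$. A cell of a higher-level box either misses $Q$ or contains it. In the latter case it precedes all cells of $Q$. Hence

$$\eta=\eta^\circ+\beta\sum_b\xi_b\bar\psi_b ,$$

where $\eta^\circ$ is known before any cell of $Q$ is exposed. Here and below, sums are over the cells of $Q$. Define

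$$U=\sum_b\zeta_b\bar\phi_b,\qquad U_b=\sum_{b'\prec b}\zeta_{b'}\bar\phi_{b'},\qquad\eta_b=\eta^\circ+\beta\sum_{b'\prec b}\xi_{b'}\bar\psi_{b'} .$$

By (5.2), $|U|$ and $|U_b|$ are bounded by a constant. Also $|\eta_b|\le C\omega(Q)$. Consider the two predictable families

$$X_b=\langle\bar\phi_b,F_{\tau_b}\rangle,\qquad Y_b=\langle\bar\phi_b,1-\varepsilon\eta_b\rangle-\varepsilon\beta|\xi_b|\langle U_b,\bar\psi_b\rangle ,$$

with $X_b=0$ when $\phi_b=0$. Expanding $\langle U,\eta\rangle$ and separating the terms with $b'\prec b$, $b'=b$ and $b'\succ b$ gives

$$\langle U,1-\varepsilon\eta\rangle=\sum_b\zeta_bY_b-\varepsilon\beta\sum_b|\xi_b|\langle\bar\phi_b,\bar\psi_b\rangle .\tag{5.4}$$

**Definition.** A box $Q$ of level greater than $d$ is *good* if

(i) $\omega(Q)\le\varepsilon^{-1/4}$;

(ii) at most a quarter of its blocks are weak;

(iii) both $(X_b)$ and $(Y_b)$ are balanced.

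**Proposition 5.2.** *If $\varepsilon$ is small and $Q$ is good, then*

$$\Phi_F(Q)\le e^{-c\varepsilon}\max_{Q'\text{ a child of }Q}\Phi_F(Q').$$

*Proof.* We may assume that $F$ does not vanish on $Q$. Let $f=\lambda F$, with $\lambda$ chosen as in the proof of Lemma 5.1, so that (5.1) holds. We must show that $\|f\|_Q\le e^{-c\varepsilon}$. By (i),

$$\tfrac12\le e^{-\varepsilon\eta}\le2,\qquad|e^{-\varepsilon\eta}-1+\varepsilon\eta|\le\varepsilon^{3/2}.\tag{5.5}$$

Define the *deficit* $D=e^{-\varepsilon\eta}-\bar f$ on $Q$. It is nonnegative by (5.1). We claim that

$$D(Q)\ge c\varepsilon|Q|.\tag{5.6}$$

This suffices. Indeed, $\eta$ has mean zero, so (5.5) and (5.6) give $f(Q)/|Q|\le1+\varepsilon^{3/2}-c\varepsilon$. Proper subcubes contribute at most $\frac12e^{\varepsilon\omega}\le\frac23$ to $\|f\|_Q$.

Let $N_1$ be the number of active blocks, and $N_2$ the number of eligible blocks which are not active. At most a fraction $C/\ell$ of the blocks are too close to the complement of $Q$ to be eligible. So by (ii),

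$$N_1+N_2\ge N/(2M^d).\tag{5.7}$$

Note also that $N\delta^d=|Q|$.

*Step 1: quadratic growth.* Let $b$ be the last cell of an eligible block $B$, and suppose that $\tau=\tau_b<\infty$. Put $f^\tau=\lambda F_\tau$ and $w=\lambda w_\tau$. By Lemma 2.2, $\Delta w=f-f^\tau$, which lies between $0$ and $f$.

By (5.1) and (5.5), every dyadic cube in $Q$ of side $t$ has $f$-mass at most $2t^{d-1}\max(t,s)$. Lemma 3.1 therefore gives

$$w\le C\rho^2\ \text{ on }\mathbb B(y,\rho),\qquad\text{for }y\in B\cap\bar A_\tau,\ \ s\le\rho\le3\ell\delta .\tag{5.8}$$

This constant depends only on $d$, and not on $M$.

*Step 2: an eligible block which is not active has deficit at least $\delta^d/2$.* If $\tau_b=\infty$, then $f=0$ on $b$, and $D(b)\ge\delta^d/2$ by (5.5).

Otherwise $|T|<\delta^d$. On $B$ the function $f^\tau$ is supported in $T\cup b$, so $f^\tau(B)\le4\delta^d$. Every cell of $B$ meets $\bar A_\tau$, so (5.8) gives $w\le C\delta^2$ on $B$.

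Let $B'$ be the cube concentric with $B$ of half its side; it is a union of cells. Take $\chi\ge0$, equal to one on $B'$, such that $\Delta\chi$ is supported in $B$ and $|\Delta\chi|\le C(M\delta)^{-2}$, with $\chi=0$ off $B$. Then

$$(f-f^\tau)(B')\le\langle\chi,\Delta w\rangle=\langle\Delta\chi,w\rangle\le CM^{d-2}\delta^d .$$

Consequently

$$D(B')\ge\big(2^{-d-1}M^d-4-CM^{d-2}\big)\delta^d .$$

We fix $M$, depending only on $d$, so that the right side is at least $\delta^d$. Summing over blocks,

$$D(Q)\ge\tfrac12\delta^dN_2 .\tag{5.9}$$

*Step 3: the flux is nearly orthogonal to $U$.* Let $b$ be the last cell of an active block. By Taylor's formula, Lemma 3.2(a),(c) and $\delta\ge\ell^{d+5}$,

$$|\Delta\phi_b(x)|\le C\delta^{-2}\big(1\{\operatorname{dist}(x,T)\le Cs\}+\ell^{-d-3}\big).$$

Moreover $\Delta\phi_b$ is supported in $\mathbb B(z_b,\ell\delta+1)$, where $w\le C(\ell\delta)^2$ by (5.8). Each child in $T$ contains a point of $\bar A_\tau$, so (5.8) also gives $w\le Cs^2$ within distance $Cs$ of $T$. Therefore

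$$|\langle\phi_b,f-f^\tau\rangle|=|\langle\Delta\phi_b,w\rangle|\le C\delta^{-2}\big(\delta^ds^2+(\ell\delta)^{d+2}\ell^{-d-3}\big)\le C\delta^d/\ell .$$

The function $\Theta_b$ varies by a bounded factor on each child, and $\bar f\le2$. Hence $\sum_{x\in Q}\Theta_b(x)f(x)\le C\delta^d$. Since $0\le f^\tau\le f$, (5.2) yields

$$|\langle\bar\phi_b,f\rangle-\lambda X_b|\le C\delta^d/\ell,\qquad|\lambda X_b|\le C\delta^d .$$

Multiply by $\zeta_b$ and sum. By (iii) and Lemma 4.4(a),

$$|\langle U,\bar f\rangle|=|\langle U,f\rangle|\le C|Q|/\ell .\tag{5.10}$$

*Step 4: the upper bound $e^{-\varepsilon\eta}$ is not.* By (i) and (5.2), $|Y_b|\le C\delta^d$. So (iii) and Lemma 4.4(a) bound the first sum in (5.4) by $C|Q|/\ell$. In the second sum, (5.3) shows that each active block contributes at least $c\,c_0\delta^d$. Using (5.5) and $1/\ell\le\varepsilon^2$, we obtain

$$\langle U,e^{-\varepsilon\eta}\rangle\le-c\varepsilon\delta^dN_1+C\varepsilon^{3/2}|Q| .$$

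Subtract this from (5.10). As $D\ge0$ and $|U|\le C$,

$$C\,D(Q)\ge-\langle U,D\rangle\ge c\varepsilon\delta^dN_1-C\varepsilon^{3/2}|Q| .\tag{5.11}$$

By (5.7), one of $N_1,N_2$ is at least $N/(4M^d)$. So either (5.9) or (5.11) gives (5.6) when $\varepsilon$ is small. ∎

## 6. Growth Theorems

**Proposition 6.1.** *If $\varepsilon$ is small, then with probability at least $1-4e^{-K}$ both of the following hold.*

(a) *For every box $Q$ and every $f\ge0$,*

$$\Phi_f(Q)\le\exp(C\varepsilon^2K\log^2L)\,\max_{x\in Q}f(x)e^{\varepsilon g(x)}.$$

(b) *For every $k$ with $d\le k\le7K/8$,*

$$\Phi_F(Q^*)\le e^{-c\varepsilon K}\max_{Q\text{ of level }k}\Phi_F(Q).$$

*Proof.* Work on the event of Lemma 4.2. Starting from $Q$, repeatedly pass to a child which maximizes $\Phi_f$. Lemma 5.1 along the resulting branch gives (a).

For (b) we count the boxes of level greater than $d$ on a branch which are not good. Recall that $\log L\le C\log(1/\varepsilon)$. By Lemma 4.2, at most $C\varepsilon^{1/2}K\log^2L\le K/48$ of them violate (i).

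Fix a branch and $J=\lceil K/48\rceil$ of its boxes. By independence and Hoeffding's inequality, they all violate (ii) with probability at most $e^{-cNJ}$. By Lemma 4.4(b), they all violate (iii) with probability at most $(4e^{-N/2\ell^2})^J$. Since $N\ge\ell^6$, both bounds are at most $e^{-\ell J}$. There are at most $L^{dK}2^K$ choices of the branch and the boxes, and

$$L^{dK}2^Ke^{-\ell K/48}\le e^{-K}$$

for large $\ell$. So, outside a further event of probability $2e^{-K}$, each branch has at most $K/16$ such boxes.

Now descend from $Q^*$ to level $k$, always choosing a child which maximizes $\Phi_F$. At least $K/16$ of the steps start from good boxes. Apply Proposition 5.2 at these steps and Lemma 5.1 at the others. The resulting factor is at most

$$\exp\big(-c\varepsilon K/16+C\varepsilon^2K\log^2L\big),$$

which proves (b) for small $\varepsilon$. ∎

From now on $Q^*$ is one of the $2^d$ dyadic cubes of side $r$ which partition $[-r,r)^d$. By (4.1), $\operatorname{Var}g(x)\le C\log r$ on $Q^*$. Hence

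$$P\big(|g_{Q^*}|>(\log r)^{2/3}\big)\le2\exp\big(-c(\log r)^{1/3}\big).\tag{6.1}$$

The next lemma converts bounds on flux into bounds on mass.

**Lemma 6.2.** *Let $\kappa=E/p$ as in Lemma 2.1, and let $0<t<1$. If $\mathbb E\,p(x)\le t^{-1/2}$ for all $x\in Q^*$, then*

$$P\big(|A_\infty\cap Q^*|>2tr^d+1\big)\le P\big(F(Q^*)>t^3r^d\big)+t^{1/2}.$$

*Proof.* We have $P(\kappa(x)<t^2)\le t^2\,\mathbb E\,p(x)\le t^{3/2}$. So, with probability at least $1-t^{1/2}$, at most $tr^d$ sites of $Q^*$ have $\kappa<t^2$. By (2.1), every other site of $A_\infty\cap Q^*$, apart from the origin, carries flux at least $t^2$. ∎

*Proof of Theorem 1.1.* Normalize $h(0)=0$, and take $g=h$, $\varepsilon=\gamma$ and $V=E$. Then (4.1) holds for every $K$ with the same $\Lambda$.

By (2.1), $F(x)e^{\gamma h(x)}\le E_x$. With probability at least $1-1/r$, all $E_x$ on $Q^*$ are at most $(d+1)\log r$. Combine Proposition 6.1(b), with $k=d$, Proposition 6.1(a), and (6.1). For small $\gamma$ we obtain

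$$F(Q^*)\le t^3r^d,\qquad\text{where }t=e^{-c\gamma K}=r^{-c\gamma/\log L},$$

outside events whose probabilities are summable in $K$.

For small $\gamma$ we also have $\mathbb E\,p(x)\le r^{C\gamma^2}\le t^{-1/2}$ on $Q^*$. Lemma 6.2 and the Borel–Cantelli lemma now give

$$|A_\infty\cap[-r,r)^d|\le2^d(2tr^d+1)$$

for $r=L^K$ and all large $K$. Since $L$ is fixed and $\log L\le C\log(1/\gamma)$, part (a) follows after decreasing $c$. The lower bound in (b) follows from (a) and $n\le|A_\infty\cap[-R_n,R_n]^d|$.

For the upper bound we use Kesten's path count. If $A\ni0$ is connected and has radius at least $\rho$, then $\max H_A\le C\rho^{-1/2}$. For $d=2$ this is due to Kesten (1987a). For $d\ge3$ it follows from the capacity bound in Benjamini and Yadin (2017, Proposition 3.1).

Almost surely $|h|\le C\log\rho$ on $[-3\rho,3\rho]^d$ for all large integers $\rho$. Condition on such an $h$. While $\rho\le R_n\le2\rho$, any given site is then added next with probability at most $q=C\rho^{-1/2+C\gamma}$.

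Suppose the radius goes from $\rho$ to $2\rho$ within $m$ steps. Tracing back from the last site added, we find a path of $\rho$ sites which was filled in order during those steps. The probability of this is at most

$$C\rho^d(2d)^\rho\binom m\rho q^\rho\le C\rho^d\,(2demq/\rho)^\rho .$$

This is summable in $\rho$ for $m=\lfloor\rho/(4deq)\rfloor$. Hence $n\ge cR_n^{3/2-C\gamma}$ for all large $n$. ∎

*Proof of Theorem 1.2.* Constants may now depend on $\gamma$, $\alpha$ and $S$. Let $R=2^j$ be large, put $\varepsilon=(\log R)^{-\alpha}$, and let $r=L^K$ be the least power of $L$ which is at least $R$. Then

$$r\le LR,\qquad L\le C(\log R)^{8},\qquad\varepsilon K\asymp\frac{(\log R)^{1-\alpha}}{\log\log R}.\tag{6.2}$$

We move the high frequencies of $h$ into $V$. Let

$$S_g=\min\big(\gamma^2\varepsilon^{-2}S,\ \Lambda|\theta|^{-d}\big),\qquad S''=\gamma^2S-\varepsilon^2S_g .$$

For a large $\Lambda$, independent of $R$, condition (4.1) holds and $S''$ vanishes on $\{|\theta|\le r^{-1/8}\}$. Thus $0\le S''\le Cr^{d/8}$ and $\int S''\le C$.

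Up to an additive constant, we may therefore write $\gamma h=\varepsilon g+g''$. Here $g$ is as in Section 4, and $g''$ is an independent stationary field with spectral density $S''$. Put

$$p=e^{\varepsilon g+g''},\qquad V_x=E_xe^{-g''(x)},\qquad v=e^{-\varepsilon g},$$

so that $\kappa=Vv=E/p$. Since $S$ is integrable, $\varepsilon g(x)$ and $g''(x)$ have bounded variance. So $\mathbb E\,p(x)\le C$, and $\mu=\mathbb E\,V_x$ lies in $[1,C]$. Moreover, with probability at least $1-1/r$, the functions $v$, $1/v$ and $\kappa$ are all at most $r^{1/100}$ on $Q^*$.

For $x\ne y$ we have $|\operatorname{Cov}(V_x,V_y)|\le C|\operatorname{Cov}(g''(x),g''(y))|$. By Plancherel's theorem,

$$\sum_y\operatorname{Cov}(g''(x),g''(y))^2=C\int(S'')^2\le Cr^{d/8}.$$

So, by Cauchy–Schwarz, $\sum_{x,y\in Q'}|\operatorname{Cov}(V_x,V_y)|\le C|Q'|^{3/2}r^{d/16}$ for any cube $Q'$.

Condition on a field $g$ for which the bounds on $v$ and $1/v$ hold. If $Q'\subset Q^*$ has side at least $r^{3/4}$, Chebyshev's inequality gives

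$$P\big(\kappa(Q')>2\mu\,v(Q')\mid g\big)\le Cr^{4/100}\,r^{-3d/8}\,r^{d/16}.$$

There are at most $Cr^{d/4}$ such dyadic cubes. Hence, with probability at least $1-Cr^{-1/20}$, all of them satisfy $F(Q')\le2\mu\,v(Q')$.

Let $Q$ be a box of level $\lfloor7K/8\rfloor$. A subcube of side less than $r^{3/4}$ contributes to $\|F\|_Q$ at most

$$Lr^{1/100-1/8}\le r^{-1/100}\le\|v\|_Q .$$

Thus $\|F\|_Q\le2\mu\|v\|_Q$. Since $ve^{\varepsilon g}=1$, Proposition 6.1(a) gives

$$\Phi_F(Q)\le2\mu\exp(C\varepsilon^2K\log^2L).$$

Now apply Proposition 6.1(b) and (6.1), noting that $(\log r)^{2/3}=o(K)$. We obtain $F(Q^*)\le t^3r^d$ with $t=e^{-c\varepsilon K}$.

By (6.2), all the exceptional probabilities are summable in $j$, and so is $t^{1/2}$. Lemma 6.2 and the Borel–Cantelli lemma give

$$|A_\infty\cap[-R,R)^d|\le2^d\big(2tL^dR^d+1\big)$$

for all large $j$. By (6.2), the factor $L^d$ is absorbed by decreasing $c$. Monotonicity in the radius completes the proof. ∎

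## 7. Concluding Remarks

Proposition 6.1 makes no assumption on $V$ beyond positivity and independence of $g$. The exponential law enters only in Lemma 2.1 and in the tail and moment bounds of Section 6. The zero density found here is therefore a consequence of harmonicity and of the order in which the medium is discovered, and it does not depend on the fine details of the sticking rule.

The same observation indicates why the method stops short of $\gamma=0$. The gain in Proposition 5.2 is proportional to the relative size of the unseen fluctuation of the thresholds in a cell. For independent thresholds and a cell of side $\delta$, this size is of order $\delta^{-d/2}$, which is summable over scales. In Theorem 1.2 it is of order $(\log\delta)^{-\alpha}$, and the condition $\alpha<1$ makes the sum diverge. To treat the homogeneous model along these lines, one would have to show that the cluster produces comparable macroscopic randomness by itself.

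Both of our media are unbounded, and we do not know whether zero density can be proved for some $p$ bounded above and below. We also expect Theorem 1.1(a) to hold, with some positive loss in the exponent, for every $\gamma>0$. Our proof needs $\gamma$ small so that the gain in Proposition 5.2 exceeds the cost in Lemma 5.1.
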